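# Contour extrapolation for the classical simulation of interacting fermions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Real-time correlation functions of free fermions can be computed in polynomial time. For an interaction of local strength $\lambda$ on a $d$-dimensional lattice, the same has been proved for times with $\lambda t^{2d+1}=O(1)$. We give a randomized classical algorithm that is polynomial in the system size and in the inverse error for every fixed value of $\lambda t$, however large. The hopping may have any strength, range and time dependence, and all Keldysh components of the multi-point Green's functions are covered. We first join the two branches of the time contour by a dephasing vertex, which makes the dynamics simulable by Gaussian operations, and then remove this vertex by extrapolation. The key ingredient is a volume-independent bound on retarded compositions of arbitrary local vertices. The time scale is optimal: for any $a<1$, the regime $\lambda t^a\le1$ already contains universal quantum computation.

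## 1. Introduction

The dynamics of interacting fermions is a central subject of many-body theory and a leading target for quantum simulators. It is therefore important to know for how long a classical computer can follow it with a guaranteed error. Without interactions there is no limit, since a Gaussian state is described by its covariance matrix [1, 2]. An interaction of local strength $\lambda$ needs a time of order $1/\lambda$ to affect a given particle, and one expects the problem to remain tractable on this scale.

The known polynomial algorithms, however, stop short of it. Decompositions into Gaussian states [3] have a cost exponential in the total interaction, which is extensive. Cluster expansions of the full Hamiltonian [4] require the time to be bounded in units of the hopping. Majorana propagation [5], which has also been developed for open systems [6], keeps operators up to a degree of order $\log(1/\varepsilon)$. For $n$ modes and error $\varepsilon$ this costs $n^{O(\log(1/\varepsilon))}$.

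The closest result is that of Zhao, Marvian and Tong [7]. They estimate local expectation values in polynomial time on $d$-dimensional lattices when $\lambda t^{2d+1}=O(1)$, with improvements if the free dynamics is localized. For $\lambda t=O(1)$ in general, they obtain a quasi-polynomial algorithm with an error in the normalized Frobenius norm. To our knowledge it has remained open whether polynomial time is possible on the scale $1/\lambda$.

In this paper we show that it is, for every fixed $\lambda t$ and without any assumption on the free Hamiltonian. We use the interaction-picture Dyson series, whose terms also appear in the contour calculus of Hyrkäs, Karlsson and van Leeuwen [8], which builds on work of Danielewicz [9]. There, contour integrals are reduced to retarded compositions. These are time-ordered nested commutators, and they vanish on disconnected sets of vertices. We turn this vanishing rule into a norm inequality, and show that the inequality requires only locality and the rule itself. It therefore also holds for vertices that join the two branches of the contour, with complex coefficients. This allows analytic continuation from a dissipative problem, which is easy to simulate, to the unitary one.

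Several ingredients have precedents. González-García, Gorshkov, Cirac and Trivedi [10] showed that sufficiently strong dephasing makes interacting fermions simulable. Our sampler is a version of their result, using measurement and feedback as in [11, 12]. A related use of dephasing appears in [13]. Extrapolation in a noise strength is familiar from error mitigation [14] and from dissipation-assisted numerics [15]. The commutator bound of Section 3.2 and its iteration over time windows are fermionic versions of estimates of Kuwahara [16]. The trade of exponential convergence against exponential cost per order goes back to [17]. What is new is the inequality of Section 3.3, and the resulting proof that the dephasing can be removed at polynomial cost.

Section 2 states the result and rewrites the problem in terms of retarded compositions. Section 3 contains the bounds on vertices. In Section 4 we construct the sampler, and in Section 5 we carry out the extrapolation, first for small $\lambda t$ and then in general. Section 6 treats the Hubbard model and the optimality of the time scale, and Section 7 gives our conclusions.

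## 2. Theoretical Background and Motivation

### 2.1 Hamiltonians and correlation functions

Let $\gamma_1,\dots,\gamma_n$ be the Majorana operators of $n/2$ fermionic modes, so that $\gamma_a^\dagger=\gamma_a$ and $\{\gamma_a,\gamma_b\}=2\delta_{ab}$. For a set $S$ of indices, $\gamma_S$ is the product of the $\gamma_a$, $a\in S$, in increasing order. An operator has *degree at most $k$* if it is a linear combination of monomials $\gamma_S$ with $|S|\le k$. It is *homogeneous* of degree $k$ if only $|S|=k$ occurs.

We call an operator $i\gamma_a\gamma_b$ with $a\ne b$ a *pair*. To a set $\alpha=\{a_1<\dots<a_{2l}\}$ we assign the commuting pairs $P_j=i\gamma_{a_{2j-1}}\gamma_{a_{2j}}$ and their product $P_\alpha=P_1\cdots P_l$. The Hamiltonian is

$$
H(t)=H_0(t)+V(t),\qquad H_0=\frac i4\sum_{a,b}h_{ab}(t)\gamma_a\gamma_b,\qquad V=\sum_\alpha v_\alpha(t)P_\alpha . \tag{1}
$$

Here $h$ is an arbitrary real antisymmetric matrix, the $v_\alpha$ are real, and $\alpha$ runs over non-empty sets of even size at most $q$. The number $q$ is fixed, and all constants may depend on it. The coefficients are piecewise constant in time and are listed in the input. The local strength of the interaction is

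$$
\lambda=\max_{a,t}\sum_{\alpha\ni a}|v_\alpha(t)| . \tag{2}
$$

The initial state $\omega$ is any pure or mixed Gaussian state, given by its covariance matrix. We wish to compute

$$
G=\omega\big(\gamma_{a_1}(t_1)\cdots\gamma_{a_r}(t_r)\big), \tag{3}
$$

where the operators are in the Heisenberg picture and the times are in any order. These functions are the Keldysh components of the $r$-point Green's function. They vanish for odd $r$, so we take $r\ge2$ even. We define

$$
T=|t_1|+|t_2-t_1|+\dots+|t_r-t_{r-1}|,\qquad g=\lambda T . \tag{4}
$$

For an expectation value at time $t$ we have $g=\lambda|t|$.

**Main result.** *There is a constant $c=c(q)$ and a randomized classical algorithm that, for any $0<\varepsilon<1$, computes $G$ to within $\varepsilon$ with probability at least $2/3$, in time*

$$
\mathrm{poly}(\text{input size})\cdot\big(2^r/\varepsilon\big)^{c\,e^{cg}} . \tag{5}
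$$

For fixed $g$ this is polynomial, even if $r$ grows like $\log n$. The failure probability can be reduced by taking medians of independent runs. In the main text we treat real arithmetic as exact. Rounding is discussed in Appendix C.

### 2.2 Unfolding the contour

We add one mode that does not appear in $H$, prepare it in the vacuum, and include it in the count $n$. Let $\gamma_0$ be one of its Majorana operators, and define the pairs $Q_j=i\gamma_0\gamma_{a_j}$. The operator $\gamma_0$ is constant in time and anticommutes with every $\gamma_{a_j}(t_j)$. Hence $G=\omega(Q_1(t_1)\cdots Q_r(t_r))$.

We parametrize the path $0\to t_1\to\dots\to t_r$ by its arc length $s\in[0,T]$, and replace $H$ by $-H$ wherever the path runs backwards. This does not increase $\lambda$. The external times become $s_1\le\dots\le s_r=T$. Writing $\tau_{s,s'}(X)=U(s',s)^\dagger XU(s',s)$ for the evolution along the path, we have

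$$
G=\omega\Big(\tau_{0,s_1}\big(Q_1\,\tau_{s_1,s_2}\big(Q_2\cdots\tau_{s_{r-1},s_r}(Q_r)\big)\big)\Big). \tag{6}
$$

Every component is thus placed on a single contour with two branches. We refer to left multiplication by $Q_j$ as an *insertion*.

### 2.3 Retarded compositions

The two branches multiply an operator from the left and from the right, and their contributions combine into the vertex

$$
\mathcal K(s)X=i[V(s),X].
$$

With $\tau^0$ the free evolution, the expansion in retarded compositions [8] reads

$$
\tau_{s,s'}=\sum_{p\ge0}\ \int\limits_{s<\sigma_1<\dots<\sigma_p<s'}\!\!d^p\sigma\ \ \tau^0_{s,\sigma_1}\mathcal K(\sigma_1)\tau^0_{\sigma_1,\sigma_2}\cdots\mathcal K(\sigma_p)\tau^0_{\sigma_p,s'} . \tag{7}
$$

This is the iterated Duhamel formula, and it holds equally for any other linear perturbation of the free generator.

The free evolution acts by a real orthogonal matrix $O$, in the sense that $\tau^0(\gamma_a)=\sum_bO_{ab}\gamma_b$. Since $\gamma_S$ equals the antisymmetrized product of its factors,

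$$
\tau^0(\gamma_S)=\sum_{|S'|=|S|}\det(O_{S,S'})\,\gamma_{S'} . \tag{8}
$$

The degree is therefore preserved, but the sum of the absolute values of the coefficients is not. A Monte Carlo sum over vertex positions pays for this growth at each order. We will avoid sampling the terms of Eq. (7), and use the series only to prove analyticity.

## 3. Properties of Retarded Vertices

A *local vertex* on a set $\alpha$, with $|\alpha|\le q$, is a linear map of the form

$$
K_\alpha(\gamma_S\gamma_B)=\sum_{S'\subset\alpha}\kappa_{S'S}\,\gamma_{S'}\gamma_B\qquad(S\subset\alpha,\ B\cap\alpha=\emptyset). \tag{9}
$$

We require that $|\kappa_{S'S}|\le1$, that $\kappa_{S'S}=0$ unless $|S|-|S'|$ is even, and that

$$
\kappa_{S'\emptyset}=0\quad\text{for all }S' . \tag{10}
$$

Equation (10) is the vanishing rule: a vertex gives zero unless it is connected to the operator on which it acts. An example is $\pm\frac i2[P_\alpha,\cdot\,]$. A local vertex raises the degree by at most $q$.

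The rule suggests that a sum of vertices, acting on an operator of degree $k$, costs a factor $k$ rather than a factor $n$. For a single monomial this is immediate. We need it for arbitrary operators, in norms that are invariant under Eq. (8).

### 3.1 Reduction to disjoint vertices

Fix a time, and mark each set $\alpha$ independently with probability $|v_\alpha|/(2q\lambda)$. By Eq. (2), the probability that some other set intersecting $\alpha$ is marked is at most $1/2$. Keep the marked sets that meet no other marked set. Each $\alpha$ is then kept with probability at least $|v_\alpha|/(4q\lambda)$, and by further random deletions we make the probability exactly this number. We obtain a random family $\mathcal F$ of pairwise disjoint sets such that

$$
\sum_\alpha|v_\alpha|K_\alpha=4q\lambda\ \mathbb E\sum_{\alpha\in\mathcal F}K_\alpha . \tag{11}
$$

In any norm it is therefore enough to bound sums over disjoint sets.

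### 3.2 The commutator vertex

Let $V_{\mathcal F}=\sum_{\alpha\in\mathcal F}\mathrm{sgn}(v_\alpha)P_\alpha$, and let $X$ have degree at most $k$. Each monomial of $X$ anticommutes with at most $k$ terms of $V_{\mathcal F}$ and commutes with the others. Thus

$$
f(\theta)=e^{i\theta V_{\mathcal F}}Xe^{-i\theta V_{\mathcal F}}
$$

is a trigonometric polynomial of degree at most $2k$, with constant operator norm. Bernstein's inequality states that such a polynomial satisfies $\|f'(0)\|\le2k\sup_\theta\|f(\theta)\|$. (The operator-valued case follows from the scalar one by taking matrix elements.) With Eq. (11) we find

$$
\|\mathcal KX\|\le8q\lambda k\,\|X\| . \tag{12}
$$

### 3.3 General vertices

The argument above uses unitarity, and its conclusion fails for general vertices. For example, take $N$ disjoint pairs, and let $X$ be the Chebyshev polynomial $T_k$ of their average. Then $\|X\|\le1$. The map that multiplies each monomial by the number of these pairs it contains is a sum of disjoint local vertices. Its value on $X$, in a state where all the pairs equal $1$, tends to $T_k'(1)=k^2$ as $N\to\infty$. A factor $k^2$ per vertex would leave no radius of convergence in Eq. (7).

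We therefore change the norm. Introduce a second set of Majorana operators $\gamma'_a$, anticommuting with the first, and put $b_a=\gamma_a+i\gamma'_a$. The $b_a$ anticommute, square to zero and have norm $2$. For $X=\sum_Sx_S\gamma_S$, with homogeneous parts $X_k$, we define

$$
\widehat X=\sum_Sx_S\,b_S,\qquad \|X\|_*=\sum_k\|\widehat{X_k}\| . \tag{13}
$$

This is a fermionic analogue of measuring a polynomial on the unit disc instead of a real interval. The norm satisfies

$$
\|X\|\le\|X\|_*,\qquad\|\tau^0X\|_*=\|X\|_*,\qquad\|Q_jX\|_*\le9\|X\|_* . \tag{14}
$$

The first relation holds because averaging $\widehat X$ over the automorphisms $\gamma'_a\mapsto\pm\gamma'_a$ gives $X$. For the second, apply $O$ to both $\gamma$ and $\gamma'$. This is an automorphism, and it transforms the $b_S$ by the same formula as Eq. (8). For the third, note that for $X$ homogeneous of degree $k$,

$$
\widehat{\gamma_aX}=b_a\widehat X+\tfrac12\big(\gamma_a\widehat X-(-1)^k\widehat X\gamma_a\big).
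$$

The two terms are the parts of degree $k+1$ and $k-1$, so that $\|\gamma_aX\|_*\le3\|X\|_*$.

We now prove the central rule. *There is a constant $C_0=C_0(q)$ such that, for arbitrary local vertices $K_\alpha$ and any $X$ of degree at most $k$,*

$$
\Big\|\sum_\alpha|v_\alpha|K_\alpha X\Big\|_*\le C_0\,\lambda k\,\|X\|_* . \tag{15}
$$

By Eqs. (10) and (13) we may assume that $X$ is homogeneous of degree $k\ge1$. The proof has three steps.

(i) By Eq. (11) we consider a disjoint family $\mathcal F$. We split each vertex into at most $q(q+1)$ pieces according to the sizes $|S|=j\ge1$ and $|S'|=j'$ in Eq. (9). Each piece is again a local vertex. We may thus assume that all the $K_\alpha$ have the same $j$ and $j'$. Then $Y=\sum_{\alpha\in\mathcal F}K_\alpha X$ is homogeneous, and $\|Y\|_*=\|\widehat Y\|$.

(ii) For a set $\beta$, let $N_\beta$ be the map that multiplies $\gamma_S$ by $|S\cap\beta|$. In Appendix A we show that there is an $\eta=\eta(q)>0$ such that, for all $0<u<1$ and all complex $|\zeta|\le\eta$, the maps

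$$
u^{N_\beta}\qquad\text{and}\qquad u^{N_\alpha}+\tfrac12(1-u)\,\zeta K_\alpha \tag{16}
$$

do not increase the norm $X\mapsto\|\widehat X\|$. This holds for all operators, homogeneous or not, and it is the step that uses Eq. (10).

(iii) Let $\beta$ be the set of indices not covered by $\mathcal F$, and form

$$
X(\zeta)=u^{N_\beta}\prod_{\alpha\in\mathcal F}\Big(u^{N_\alpha}+\tfrac12(1-u)\zeta K_\alpha\Big)X .
$$

This is a polynomial in $\zeta$, and by step (ii) we have $\|\widehat{X(\zeta)}\|\le\|\widehat X\|$ for $|\zeta|\le\eta$. A monomial of $X$ on which $K_\alpha$ does not vanish has exactly $k-j$ factors outside $\alpha$. The coefficient of $\zeta$ is therefore $\frac12(1-u)u^{k-j}\,Y$. Cauchy's estimate, with the choice $u=k/(k+1)$, gives

$$
\|\widehat Y\|\le\frac{2\|\widehat X\|}{\eta(1-u)u^{k}}\le\frac{4e}{\eta}\,k\,\|\widehat X\| .
$$

This proves Eq. (15) with $C_0=16e\,q^2(q+1)/\eta$.

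## 4. Joining the Two Branches

We will use the following standard facts [1, 2]. Evolution with a quadratic Hamiltonian maps Gaussian states to Gaussian states. So does the projective measurement of a pair, conditioned on its outcome. The outcome probabilities and the new covariance matrices can be computed in polynomial time. We now build the interaction vertex from these operations, at the price of an additional vertex.

### 4.1 A single pair

For a pair $P$ we define

$$
DX=\tfrac12(X+PXP),\qquad AX=\tfrac12\{P,X\},\qquad JX=\tfrac i2[P,X].
$$

A monomial $X$ either commutes or anticommutes with $P$. In the first case $(DX,AX,JX)=(X,PX,0)$, and in the second case $(DX,AX,JX)=(0,0,iPX)$.

A measurement of $P$ with outcome $\sigma=\pm1$, and a rotation with sign $\sigma$, act on observables as

$$
\frac{1+\sigma P}2\,X\,\frac{1+\sigma P}2=\tfrac12(D+\sigma A)X,\qquad e^{i\sigma\pi P/4}Xe^{-i\sigma\pi P/4}=(D+\sigma J)X. \tag{17}
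$$

### 4.2 Products of pairs

As an example, take $P_\alpha=P_1P_2$. If we measure $P_1$ and rotate $P_2$ with the sign just measured, Eq. (17) gives the map $D_1D_2+A_1J_2$. Exchanging the two pairs gives $D_1D_2+J_1A_2$. The sum of these maps is $2D_1D_2+\frac i2[P_\alpha,\cdot\,]$, which contains the desired commutator.

In the general case $P_\alpha=P_1\cdots P_l$, the maps belonging to different pairs commute. Let $I\subset\{1,\dots,l\}$ have odd size, and put

$$
\sigma_I=\mathrm{sgn}(v_\alpha)\,i^{1-|I|}=\pm1 .
$$

We define an operation $\Lambda_{\alpha,I}$ as follows. Measure $P_j$ for $j\notin I$, obtaining outcomes $\sigma_j$. Choose the signs $\sigma_j$, $j\in I$, uniformly subject to $\sigma_1\cdots\sigma_l=\sigma_I$. Then rotate each $P_j$, $j\in I$, with the sign $\sigma_j$.

By Eq. (17), $\Lambda_{\alpha,I}$ is the uniform average of

$$
\prod_{j\notin I}(D_j+\sigma_jA_j)\prod_{j\in I}(D_j+\sigma_jJ_j)
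$$

over the $2^{l-1}$ sign vectors with product $\sigma_I$. Only the empty product and the full product of the signs survive this average, so that

$$
\Lambda_{\alpha,I}=D_\alpha+\sigma_I\prod_{j\notin I}A_j\prod_{j\in I}J_j,\qquad D_\alpha=D_1\cdots D_l .
$$

The last term maps a monomial $X$ to $i\,\mathrm{sgn}(v_\alpha)P_\alpha X$ if $X$ anticommutes with exactly the pairs in $I$, and to zero otherwise. On the other hand, $i[P_\alpha,X]$ equals $2iP_\alpha X$ if $X$ anticommutes with an odd number of the pairs, and zero otherwise. Summing over the $2^{l-1}$ sets $I$ and over $\alpha$, we obtain

$$
\sum_{\alpha,I}2|v_\alpha|(\Lambda_{\alpha,I}-1)=\mathcal K-\mathcal D,\qquad\mathcal D=\sum_\alpha2^{|\alpha|/2}|v_\alpha|(1-D_\alpha). \tag{18}
$$

The dephasing vertex $\mathcal D$ multiplies from the left and the right simultaneously, and so joins the two branches. Nevertheless, $1-D_\alpha$ is a local vertex in the sense of Eqs. (9) and (10). By Eq. (15) there is thus a constant $C=C(q)\ge1$ such that, for $X$ of degree at most $k$,

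$$
\|\mathcal KX\|_*\le C\lambda k\|X\|_*,\qquad\|\mathcal DX\|_*\le C\lambda k\|X\|_* . \tag{19}
$$

### 4.3 The sampling recipe

We divide $[0,T]$ into $m$ equal windows, numbered from $s=T$ downwards, so that window 1 acts first in Eq. (6). In window $j$ we make the replacement

$$
\mathcal K\ \to\ z_j\mathcal K-w\mathcal D .
$$

Equation (6) then defines an entire function $F(z,w)$ of $z=(z_1,\dots,z_m)$ and $w$, with

$$
G=F(1,\dots,1,0).
$$

Suppose that $0\le z_j\le w$ for all $j$. By Eq. (18), the perturbation $z_j(\mathcal K-\mathcal D)-(w-z_j)\mathcal D$ is a sum of terms $\mu(\Lambda-1)$, where $\mu\ge0$ and $\Lambda$ is one of the operations $\Lambda_{\alpha,I}$ or $D_\alpha$. The evolution is therefore the average of free evolutions interrupted by these operations at Poisson rates $\mu$. The insertions can be written as $QX=(A-iJ)X$, where $A$ and $J$ belong to the pair $Q$. This leads to the following recipe.

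(i) Start from the covariance matrix of $\omega$ and the weight $Z=1$. Evolve with $H_0$ in the direction of increasing $s$.

(ii) In window $j$, apply each $\Lambda_{\alpha,I}$ at rate $2z_j|v_\alpha|$. At rate $(w-z_j)2^{|\alpha|/2}|v_\alpha|$, measure all the pairs of $\alpha$, which implements $D_\alpha$.

(iii) At each insertion $Q$, toss a fair coin. On heads, measure $Q$ and multiply $Z$ by $2\sigma$, where $\sigma$ is the outcome. On tails, rotate $Q$ with a uniformly random sign $\sigma$ and multiply $Z$ by $-2i\sigma$.

By Eq. (17), step (iii) averages to $A-iJ$. The final weight thus satisfies

$$
\mathbb E\,Z=F(z,w),\qquad|Z|=2^r . \tag{20}
$$

The state is Gaussian throughout each run. The expected number of events in step (ii) is at most $2^{q/2}nwg$. Below we always have $wg\le1$, so that a run takes polynomial time.

## 5. Extrapolating to the Unitary Evolution

### 5.1 Analyticity in the couplings

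Let $F_p$ be the part of $F$ that is homogeneous of degree $p$ in $(z,w)$. By Eqs. (6) and (7), it is an integral over $p$ ordered times, with total volume $T^p/p!$. The integrand is obtained by applying $p$ vertices, $r$ insertions and free evolutions to the identity operator, and taking the expectation in $\omega$. After $l$ vertices the degree is at most $2r+lq$.

For integers $k\ge1$ we have

$$
\frac1{p!}\prod_{l=0}^{p-1}(k+lq)\le q^p\binom{k+p-1}{p}\le2^k(2q)^p . \tag{21}
$$

If all $|z_j|$ and $|w|$ are at most $\rho$, then Eqs. (14), (19) and (21) give

$$
|F_p(z,w)|\le9^r\,(2\rho Cg)^p\,2^{2r}(2q)^p=36^r(4qCg\rho)^p . \tag{22}
$$

Neither $n$ nor $H_0$ appears in this bound.

We will interpolate at the nodes $l/M$, $l=0,\dots,M$. Let $\ell_l(x)$ be the corresponding Lagrange polynomials, and let $\|\ell_l\|_1$ be the sum of the absolute values of the coefficients of $\ell_l$. In Appendix B we show that

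$$
\sum_{l=0}^M\|\ell_l\|_1\le17^M . \tag{23}
$$

### 5.2 A single time window

The mechanism is seen most easily when $y=8qCg\le1/34$. We take $m=1$ and $z=1$, and extrapolate from $w\in[1,2]$ to $w=0$:

$$
G\approx\sum_{l=0}^M\ell_l(-1)\,F(1,1+l/M).
$$

The formula is exact for $F_0+\dots+F_M$. By Eq. (22), the remainder of the series is at most $36^ry^M$ at all the points involved. The error is therefore at most $2\cdot36^r(17y)^M$.

Each value on the right can be sampled by Eq. (20), and the statistical error is amplified by at most $17^M$. For fixed $r$, a total of $O(\varepsilon^{-2-\delta})$ runs is thus sufficient, where

$$
\delta=\frac{2\log17}{\log(1/(17y))}.
$$

As $g\to0$, this approaches the usual Monte Carlo scaling.

### 5.3 Multiple time windows

For large $g$ the point $z=(1,\dots,1)$ lies outside the region where Eq. (22) is useful. We then proceed in three steps. We express $G$ through finitely many Taylor coefficients of $F$ at the origin, recover these from values that can be sampled, and count the runs. We set

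$$
m=\max\big(1,\lceil32q^2g\rceil\big),\qquad L=\lceil\log_2(8m/\varepsilon)\rceil,\qquad\nu=(q+1)^m(2r+L). \tag{24}
$$

(i) *Truncation.* Here $w=0$, and we use the operator norm. Let $\mathcal T_j$ be the exact map of window $j$, with $z_j=1$ and including the insertions in that window. An insertion on a boundary is assigned to the adjacent window with the smaller number. Each $\mathcal T_j$ is an isometry. Let $\mathcal T_j'$ be its expansion up to order $M_j$ in $\mathcal K$, where

$$
k_0=2r,\qquad M_j=k_{j-1}+L,\qquad k_j=k_{j-1}+qM_j .
$$

This recursion gives $M_j=(q+1)^{j-1}(2r+L)$, so that $\sum_jM_j\le\nu$.

Put $X_j=\mathcal T_j\cdots\mathcal T_1(1)$ and $X_j'=\mathcal T_j'\cdots\mathcal T_1'(1)$. The degree of $X'_{j-1}$, plus twice the number of insertions still to come, is at most $k_{j-1}$. By Eqs. (12) and (21), the term of order $p$ in $\mathcal T_jX'_{j-1}$ has norm at most

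$$
2^{k_{j-1}}\big(16q^2g/m\big)^p\,\|X'_{j-1}\|\le2^{k_{j-1}-p}\,\|X'_{j-1}\| .
$$

Summing over $p>M_j$ gives $\|(\mathcal T_j-\mathcal T_j')X'_{j-1}\|\le2^{-L}\|X'_{j-1}\|$. Since $\|X_{j-1}\|=1$, the errors $e_j=\|X_j-X_j'\|$ satisfy

$$
1+e_j\le(1+2^{-L})(1+e_{j-1}).
$$

Hence $e_m\le e^{\varepsilon/8}-1\le\varepsilon/4$. If $f_{p_1\dots p_m}$ denotes the coefficient of $z_1^{p_1}\cdots z_m^{p_m}$ in $F(z,0)$, we have shown that

$$
|G-G'|\le\frac\varepsilon4,\qquad G'=\omega(X'_m)=\sum_{p_1\le M_1,\dots,\,p_m\le M_m}f_{p_1\dots p_m} . \tag{25}
$$

(ii) *Interpolation.* Let

$$
M=2\nu,\qquad R=\frac1{8qC(1+g)},\qquad\xi=\frac{R^2}{6\cdot17^{2(m+1)}} .
$$

For $\mathbf l=(l_0,\dots,l_m)\in\{0,\dots,M\}^{m+1}$, let $F(\mathbf l)$ denote the value of $F$ at

$$
z_j=\xi\,l_j/M,\qquad w=\xi\,(1+l_0/M).
$$

These points satisfy $0\le z_j\le w\le2\xi$, so that the recipe of Section 4.3 applies to all of them. We define the weights

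$$
c_{\mathbf l}=\ell_{l_0}(-1)\prod_{j=1}^m\ \sum_{p=0}^{M_j}\xi^{-p}\,[x^p]\ell_{l_j}(x), \tag{26}
$$

where $[x^p]$ extracts the coefficient of $x^p$. By Eq. (23),

$$
W=\sum_{\mathbf l}|c_{\mathbf l}|\le\xi^{-\nu}\,17^{2\nu(m+1)} . \tag{27}
$$

Lagrange interpolation is exact for polynomials of degree at most $M$ in each variable. Applied to such a polynomial, the weights (26) set $w=0$ and sum the coefficients with $p_j\le M_j$. Since $\sum_jM_j\le M$, they give exactly $G'$ when applied to $F_0+\dots+F_M$.

By Eq. (22), $|F_p|\le36^r(\xi/R)^p$ at every node. As $\xi/R\le1/2$, the remainder of the series is at most $36^r(\xi/R)^{2\nu}$ there. Using $\nu\ge2r+L$, we obtain

$$
\Big|G'-\sum_{\mathbf l}c_{\mathbf l}F(\mathbf l)\Big|\le36^r\Big(\frac{17^{2(m+1)}\xi}{R^2}\Big)^{\nu}=36^r\,6^{-\nu}\le6^{-L}\le\frac\varepsilon8 . \tag{28}
$$

(iii) *Sampling.* Draw $\mathbf l$ with probability $|c_{\mathbf l}|/W$. This can be done one coordinate at a time, since Eq. (26) is a product. Perform one run at this node, and record $W\,\mathrm{sgn}(c_{\mathbf l})\,Z$.

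By Eqs. (20), (25) and (28), the recorded number has modulus $2^rW$, and its mean is within $3\varepsilon/8$ of $G$. By Chebyshev's inequality, the average of

$$
\big\lceil24\cdot4^rW^2/\varepsilon^2\big\rceil \tag{29}
$$

independent runs is within $\varepsilon/2$ of this mean with probability at least $5/6$.

It remains to estimate $W$. We have $\log(1/\xi)=O(m)$, so Eqs. (24) and (27) give

$$
\log W=O(m\nu)=O\big(m\log(2m)\,(q+1)^m\big)\cdot\log(2^r/\varepsilon).
$$

Since $m\le1+32q^2g$, the number of runs is at most $(2^r/\varepsilon)^{ce^{cg}}$ for a suitable $c=c(q)$. The factors of the weights are computed in time polynomial in $\nu$. Together with Appendix C, this proves the main result.

## 6. The Hubbard Model and the Optimal Time Scale

### 6.1 The Hubbard model

Up to quadratic terms and a constant, the Hubbard interaction is

$$
\frac U4\sum_x(2n_{x\uparrow}-1)(2n_{x\downarrow}-1).
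$$

Each factor is a pair, so that $q=4$ and $\lambda=|U|/4$.

Consider a quench from any Slater determinant, BCS state or free thermal state. At every fixed value of $|U|t$, the double occupancy, the lesser and greater Green's functions and the out-of-time-order correlators can all be computed in polynomial time. The same is true of the joint distribution of the occupations of $O(\log n)$ modes, since each of its polynomially many probabilities is an average of functions of the form (3) with $r=O(\log n)$.

These statements hold on any graph and in any time-dependent one-body field. As $G$ is linear in $\omega$, the initial state may also be any mixture of Gaussian states that can be sampled efficiently.

### 6.2 Longer times

Consider a quantum circuit on $N$ qubits with $\Delta$ layers, each made of single-qubit gates and controlled-$Z$ gates on arbitrary disjoint couples of qubits. We encode qubit $j$ as one particle in the modes $2j-1$ and $2j$ of a chain. A layer is implemented in two steps.

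(i) Single-qubit gates and permutations of the qubits are, up to an overall phase, one-particle unitaries. Any such unitary is a product of $O(N^2)$ nearest-neighbour rotations and phases. It therefore takes a time $O(N^2)$ with nearest-neighbour quadratic terms of unit strength.

(ii) Once the coupled qubits are adjacent, a controlled-$Z$ gate equals $e^{i\pi Z_jZ_{j+1}/4}$ up to single-qubit gates. On the code space, $Z_jZ_{j+1}$ is, up to a sign, the product of the parities of the modes $2j$ and $2j+1$. All these gates are thus produced in parallel by a nearest-neighbour interaction of strength $\lambda$, acting for a time $\pi/(4\lambda)$.

For $\lambda\le N^{-2}$ the total time is $t=O(\Delta/\lambda)$. The expectation value of the output qubit is an equal-time two-point function, with a Slater determinant as the initial state.

Now fix $a<1$. Then $\lambda t^a=O(\lambda^{1-a}\Delta^a)$, which is at most $1$ for a suitable $\lambda=1/\mathrm{poly}(N,\Delta)$. A polynomial algorithm for the Hamiltonians (1) in the regime $\lambda t^a\le1$ would therefore imply $\mathsf{BPP}=\mathsf{BQP}$. This is so even for a chain with bounded, piecewise constant couplings. For $a\ge1$ and $t\ge1$, the regime $\lambda t^a=O(1)$ is covered by Eq. (5). Unless $\mathsf{BPP}=\mathsf{BQP}$, the threshold exponent is thus exactly $a=1$, in every dimension.

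The same construction has $g=O(\Delta)$. A running time of $\mathrm{poly}(\text{input size})\cdot\exp(e^{o(g)})$ at constant error would give the output probability of any circuit of depth $O(\log N)$ in time $\exp(N^{o(1)})$. Barring such an algorithm, the doubly exponential dependence on $g$ in Eq. (5) is also necessary.

## 7. Conclusions

We have shown that real-time correlation functions of interacting fermions, starting from a Gaussian state, can be computed classically in polynomial time whenever the product of the local interaction strength and the time is bounded. The free Hamiltonian plays no role in this condition, and the power of the time cannot be lowered unless quantum computers can be simulated efficiently.

The proof rests on the vanishing of retarded compositions on disconnected sets. In the norm (13), this rule bounds any sum of local vertices linearly in the degree, whether or not the vertices come from a Hamiltonian. The dephasing that makes the dynamics simulable thereby becomes an analytic perturbation that can be removed.

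We have not optimized the constants, and the exponent in Eq. (5) is large unless $g$ is small. It remains to be seen how the single-window scheme performs in practice, and whether the method extends to interacting thermal states through the vertical branch of the contour.

## Appendix A. Local Contractions

Here we prove the statement about the maps (16). We use three standard facts on linear maps of a matrix algebra [18]:

- A map preserves adjoints if and only if its Choi matrix is Hermitian.
- It is completely positive if and only if its Choi matrix is positive semi-definite.
- If $\Lambda$ is unital and completely positive, then $\Lambda\otimes\mathrm{id}$ does not increase the operator norm.

For disjoint sets $S$ and $B$ we have $\widehat{\gamma_S\gamma_B}=b_Sb_B$. We may therefore regard $N_\beta$ and $K_\alpha$ as acting on polynomials in the $b_a$, by the same formulas as before.

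Let $\varphi_\theta$ be the automorphism that rotates $(\gamma_a,\gamma_a')$ for $a\in\beta$ in such a way that $b_a\mapsto e^{i\theta}b_a$. The Poisson kernel

$$
\pi_u(\theta)=\sum_{j\in\mathbb Z}u^{|j|}e^{ij\theta}
$$

has mean one and satisfies $\pi_u\ge(1-u)/(1+u)\ge(1-u)/2$. On polynomials in the $b_a$,

$$
u^{N_\beta}=\int_0^{2\pi}\frac{d\theta}{2\pi}\,\pi_u(\theta)\,\varphi_\theta . \tag{A.1}
$$

This is an average of automorphisms, which proves the claim for the first map.

For the second map we take $\beta=\alpha$. The operators $\gamma_a,\gamma'_a$ with $a\in\alpha$ generate a full matrix algebra $\mathfrak A$, of matrices of size $2^{|\alpha|}$. Let $E(Y)=\mathrm{tr}(Y)\,1$, where $\mathrm{tr}$ is the normalized trace. Let $\Pi$ be the trace-orthogonal projection of $\mathfrak A$ onto the span of the $b_S$ with $\emptyset\ne S\subset\alpha$.

Under $\varphi_\theta$, the operators $b_S$, $1$ and $b_S^\dagger$ acquire the phases $e^{i|S|\theta}$, $1$ and $e^{-i|S|\theta}$. Operators with different phases are orthogonal, so $\Pi$ annihilates $1$ and all the $b_S^\dagger$. We define

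$$
E_\zeta(Y)=E(Y)+\zeta K_\alpha\Pi(Y)+\big(\zeta K_\alpha\Pi(Y^\dagger)\big)^\dagger .
$$

This map is linear and unital, and it preserves adjoints and fermion parity. On polynomials in the $b_a$ the last term vanishes, and Eq. (10) gives $K_\alpha\Pi=K_\alpha$. On such polynomials we therefore have $E_\zeta=E+\zeta K_\alpha$.

The Choi matrix of $E$ is $2^{-|\alpha|}$ times the identity. The Choi matrix of $E_\zeta-E$ is Hermitian. Since $|\kappa_{S'S}|\le1$, its norm is at most $|\zeta|$ times a constant depending only on $q$. There is thus an $\eta=\eta(q)>0$ such that $E_\zeta$ is completely positive for $|\zeta|\le\eta$. For such $\zeta$, the map

$$
\Lambda=\int_0^{2\pi}\frac{d\theta}{2\pi}\Big(\pi_u(\theta)-\frac{1-u}2\Big)\varphi_\theta+\frac{1-u}2\,E_\zeta
$$

is unital, completely positive and parity preserving. On polynomials in the $b_a$, the uniform average of $\varphi_\theta$ equals $E$. By Eq. (A.1), $\Lambda$ acts on them as $u^{N_\alpha}+\frac12(1-u)\zeta K_\alpha$.

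Finally we include the remaining modes. Represent the generators belonging to $\alpha$ in the form $y\otimes\mathcal P$, and the other generators in the form $1\otimes y'$, where $\mathcal P$ is the parity operator of the second factor. An even element $Y$ of $\mathfrak A$ is then represented by $Y\otimes1$, and an odd one by $Y\otimes\mathcal P$. Because $\Lambda$ preserves parity, $\Lambda\otimes\mathrm{id}$ maps $b_Sb_B$ to $\Lambda(b_S)b_B$ whenever $S\subset\alpha$ and $B\cap\alpha=\emptyset$. The second map in Eq. (16) is thus a restriction of the contraction $\Lambda\otimes\mathrm{id}$, which completes the proof.

## Appendix B. The Interpolation Weights

The Lagrange polynomials are

$$
\ell_l(x)=\prod_{j\ne l}\frac{x-j/M}{(l-j)/M}.
$$

The norm $\|\cdot\|_1$ is submultiplicative, and each factor in the numerator has norm at most $2$. Therefore

$$
\sum_{l=0}^M\|\ell_l\|_1\le\sum_{l=0}^M\frac{(2M)^M}{l!\,(M-l)!}=\frac{(4M)^M}{M!}\le(4e)^M ,
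$$

which implies Eq. (23). In Section 5 we have also used $|\ell_l(-1)|\le\|\ell_l\|_1$.

## Appendix C. Finite Precision

It suffices to reproduce the distribution of each run to within $\delta_0=\varepsilon/(2^{r+4}W)$ in total variation. This adds at most $\varepsilon/8$ to the bias, which then remains at most $\varepsilon/2$.

The number of events in a run is a Poisson variable of mean $O(n)$. We stop a run after $J_0=O(n+r+\log(1/\delta_0))$ elementary measurements and rotations, with the constant chosen so that this affects a fraction at most $\delta_0/4$ of the runs. Measurement outcomes of conditional probability below $\delta_0/(8J_0)$ occur in at most another fraction $\delta_0/4$.

The update of the covariance matrix after a measurement is a rational function of bounded degree, whose denominator is the probability of the outcome [2]. On the remaining runs, each step therefore amplifies an existing error by at most $\mathrm{poly}(nJ_0/\delta_0)$. Free evolution is an orthogonal conjugation. Its matrix exponential can be computed by scaling and squaring, in time polynomial in $n$, in $\log(2+T\max_t\|h(t)\|)$ and in the number of digits.

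A number of digits polynomial in the input size and in $\log(1/\delta_0)$ is thus sufficient for the event times, the probabilities and the covariance matrices. Since $\log(1/\delta_0)=O(m\nu)$, this cost is absorbed in Eq. (5).
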